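\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bl}{\mathcal{B}\ell}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\KU}{\mathit{KU}}
\newcommand{\KO}{\mathit{KO}}

\begin{document}
\title[Linking Forms and the Solvable Filtration]{Higher-Order Linking Forms
Characterize the Solvable Filtration up to a Shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algebraic description of the Cochran--Orr--Teichner filtration of
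the knot concordance group, up to a shift of two in the index. If a knot is
$(n+1)$-solvable, then its unlocalized higher-order linking forms stably admit
a tower of metabolizers up to order $n$. Conversely, such a tower up to order
$n+1$ makes the knot $(n)$-solvable. In particular, the linking forms
characterize the intersection of the filtration exactly. We also show that the
class of a knot modulo $(n)$-solvable knots is determined by the quotient
$G/G^{(n+3)}$ of its group, together with the meridian and longitude.
\end{abstract}

\maketitle

\section{Introduction}

In 2003, Cochran, Orr, and Teichner \cite{cot} filtered the knot concordance
group $\mathcal{C}$ by the subgroups $\cF_n$ of $(n)$-solvable knots.
Membership in $\cF_n$ is defined by the existence of a certain 4-manifold. At
the beginning of the filtration this condition can be replaced by algebra: a
knot is $(0.5)$-solvable exactly when its classical Blanchfield form has a
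metabolizer. Further along, the higher-order linking forms of \cite{cot},
\cite{nckt}, and \cite{leidy} have supplied necessary conditions. We show that
they also supply sufficient ones, provided that the coefficients are left
unlocalized, as they are in the work of Leidy \cite{leidy}.

We will call a knot \emph{algebraically slice of order $n$} if the group of its
zero surgery maps onto $G/G^{(n+2)}$, for some group $G$ of deficiency one with
$H_1(G)\cong\Z$, so that the kernels on the modules of orders $0,\dots,n$ are
metabolizers for the linking forms (Definition \ref{algslice}). As usual in
Witt theory, $K$ has this property \emph{stably} if there is a knot $J$ in
$S^3$ such that both $J$ and $K\#J$ have it.

\begin{main}
Let $K$ be a knot in $S^3$ and let $n\geq 0$.
\begin{enumerate}
\item If $K$ is $(n+1)$-solvable, then $K$ is stably algebraically slice of
order $n$.
\item If $K$ is stably algebraically slice of order $n+1$, then $K$ is
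$(n)$-solvable.
\end{enumerate}
In particular, $K\in\bigcap_n\cF_n$ if and only if $K$ is stably algebraically
slice of every order.
\end{main}

The hypothesis of (2) mentions no 4-manifold, signature, or bordism class.
Thus every obstruction to $(n)$-solvability, including those given by
Casson--Gordon invariants and L$^2$-signatures, vanishes once the linking forms
have a long enough tower of metabolizers. In Section \ref{applications} we
give three applications.
\begin{itemize}
\item If two knot groups are isomorphic modulo their $(n+3)$rd derived
subgroups, preserving meridian and longitude, then the knots are equal in
$\mathcal{C}/\cF_n$ and have isomorphic $n$th-order linking forms.
\item A fibered knot is $(n)$-solvable if its closed monodromy extends over a
handlebody modulo the $(n+2)$nd derived subgroup.
\item Every $(n+2)$-positive knot, in the sense of \cite{chh}, is
$(n)$-solvable.
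\end{itemize}

All manifolds below are smooth and oriented. The locally flat definition of
solvability gives the same set of knots, by stable smoothing (see
\cite[\S 8.6]{fq} and \cite[Remark 4.1]{ray}). We write $E(K)$ for the
exterior of $K$, $M_K$ for its zero surgery, and $-K$ for its concordance
inverse.

To place the theorem, we recall what is known. The classical statement is the
following.

\begin{theorem}[\cite{kearton}; \cite{cot}, Theorem 1.1 and Remark 1.3]
\label{classical}
A knot is $(0.5)$-solvable if and only if it is algebraically slice, and this
holds if and only if its Alexander module has a submodule $P$ with
$P=P^{\perp}$ for the Blanchfield form.
\end{theorem}

Cochran, Orr, and Teichner showed that a solution gives self-annihilating
submodules for linking forms over certain principal ideal domains
\cite[Theorem 4.4]{cot}, and Cochran, Harvey, and Leidy \cite{chl} proved
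isotropy with more general coefficients. Part (1) is an integral version of
these results. Powell \cite{powell} assembled the metabelian obstructions into
a homomorphism from $\mathcal{C}/\cF_{1.5}$ to an algebraically defined group,
and asked how close it is to an isomorphism. Part (2) is a completeness
statement of that kind at all orders, although it does not concern his
particular group.

The closest earlier sufficient condition is due to Friedl and Teichner
\cite{ft}. They proved that $K$ is topologically slice if $\pi_1(M_K)$ maps
onto $\Z$ or $\Z\ltimes\Z[1/2]$ with vanishing linking form, and they
conjectured an extension to ribbon groups for which topological surgery works.
Our definition is a finite-order version of their condition. At a low level of
the filtration, Davis, Martin, Otto, and Park \cite{dmop} showed that
algebraically slice knots of genus one are $(1)$-solvable.

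The difficulty in part (2) is that the solvable groups $G/G^{(k)}$ usually have
infinite cohomological dimension, so that their bordism groups and L-groups are
very large. Our main tool, Theorem \ref{Ltheory}, is that every class in
$L_4(\Z[G/G^{(k+1)}])$ reduces to an ordinary signature over
$\Z[G/G^{(k)}]$. The disk embedding theorem is not used.

We do not know whether the shift in the index is optimal, or whether the
stabilization in (1) is needed. We also do not decide whether the knots in
$\bigcap_n\cF_n$ are topologically slice.

\section{Higher-Order Linking Forms and Metabolizers}

We index the derived series by $G^{(0)}=G$ and $G^{(k+1)}=[G^{(k)},G^{(k)}]$.
By a \emph{model group} we mean a group $G$ with $H_1(G)\cong\Z$ that has a
presentation with $r$ generators and $r-1$ relators. Knot groups and ribbon
groups are examples. The presentation complex $X$ has the homology of a circle,
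so $H_2(G)=0$. We set
\[
\Gamma_k=G/G^{(k+1)},\qquad k\geq -1 .
\]

\begin{lemma}[Strebel \cite{strebel}]\label{strebel}
For a model group $G$ and all $k\geq0$, the group $G^{(k)}/G^{(k+1)}$ is
torsion-free and $H_2(X;\Z\Gamma_k)=0$.
\end{lemma}

Hence $\Gamma_k$ is poly-(torsion-free abelian), and $\Z\Gamma_k$ is an Ore
domain. Its skew field of fractions $\cK_k$ is flat over it
\cite[\S 2]{cot}.

Let $K$ be a knot in a homology sphere, let $M=M_K$, and let
$\phi:\pi_1(M)\to\Gamma_{n+1}$ be an epimorphism. For $0\leq k\leq n$, let
$N_k$ be the kernel of the induced map to $\Gamma_k$. We have
$H_*(M;\cK_k)=0$ by \cite[\S 2]{cot}, so the Bockstein
$B:H_2(M;\cK_k/\Z\Gamma_k)\to H_1(M;\Z\Gamma_k)$ is an isomorphism. Following
\cite[\S\S 2, 6]{leidy}, we associate to $x\in H_1(M;\Z\Gamma_k)$ the class
\[
\xi_x=P.D.\bigl(B^{-1}x\bigr)\in H^1(M;\cK_k/\Z\Gamma_k),
\]
and define the linking form by $\Bl_k(x,y)=\xi_x(y)$. Geometrically, if a
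2-chain $\alpha$ has boundary $x\gamma$ with $0\neq\gamma\in\Z\Gamma_k$, then
$\Bl_k(x,y)$ is $\overline{\gamma}^{\,-1}$ times the equivariant intersection
number of $\alpha$ with $y$. We suppress the conversions between left and right
modules given by the involution. Set
\begin{align*}
P_k&=\ker\Bigl(H_1(M;\Z\Gamma_k)=N_k/[N_k,N_k]
\overset{\phi}{\longrightarrow}G^{(k+1)}/G^{(k+2)}\Bigr),\\
P_k^{\perp}&=\{x : \Bl_k(x,y)=0\text{ for all }y\in P_k\}.
\end{align*}

\begin{definition}\label{algslice}
The knot $K$ is algebraically slice of order $n$ if there are a model group $G$
and an epimorphism $\phi:\pi_1(M_K)\to\Gamma_{n+1}$ such that
$P_k=P_k^{\perp}$ for $0\leq k\leq n$.
\end{definition}

The subgroup $N_{k+1}$ is the preimage of $P_k$ in $N_k$. So each metabolizer
determines the coefficient system for the next linking form, which is why we
speak of a tower. By Theorem \ref{classical}, the condition for $k=0$ implies
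that $K$ is algebraically slice, and so has Arf invariant zero.

We use the geometric form of the definition of solvability (see
\cite[\S 8]{cot} and \cite{chl}), along with a weaker variant.

\begin{definition}
A weak $(n)$-solution for $K$ is a compact connected 4-manifold $W$ with
$\partial W=M_K$ and $H_1(M_K)\to H_1(W)$ an isomorphism, together with closed
connected embedded surfaces representing a basis of $H_2(W)$, such that
\begin{enumerate}
\item the fundamental group of each surface maps into $\pi_1(W)^{(n)}$;
\item each component of the union of the surfaces is either one surface of
self-intersection $\pm1$, or a pair $L,D$ meeting transversely in one point
with $L\cdot L=0$.
\end{enumerate}
It is an $(n)$-solution if only pairs occur and $D\cdot D=0$ in each of them.
The knot is $(n)$-solvable if it has an $(n)$-solution.
\end{definition}

An $(n)$-solution is spin, since its intersection form is even and its first
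homology is torsion-free. The following standard lemma produces the surfaces.

\begin{lemma}\label{tubing}
Let $W$ be compact and connected, with $\partial W=M_K$ and
$H_1(M_K)\to H_1(W)$ an isomorphism. Suppose that
$Q=\pi_1(W)/\pi_1(W)^{(n)}$ is torsion-free and that $H_2(W;\Z Q)$ contains
$b_2(W)$ classes whose intersection matrix is the standard hyperbolic matrix.
Then $W$ is an $(n)$-solution.
\end{lemma}

\begin{proof}
The group $H_2(W)$ is free because $H^3(W)\cong H_1(W,M_K)=0$. So the classes
map to a basis of it. Represent them by connected surfaces in the $Q$-cover,
and project these to generic immersions in $W$. Add kinks so that the identity
has coefficient zero in each self-intersection number $\mu$. If $e$ is the
normal Euler number, then $\mu+\overline{\mu}+e=0$. Since $Q$ has no elements
of order two, $e=0$ and $\mu=0$. All unwanted double points therefore occur in
pairs with opposite signs and equal elements of $Q$. Remove each pair by adding
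a tube to one sheet along an arc in the other. The new loops are trivial in
$Q$.
\end{proof}

\section{Metabolizers and the Equivariant Intersection Form}

Let $\phi:\pi_1(M)\to\Gamma_{k+1}$ be an epimorphism. We say that a compact
connected 4-manifold $V$ with $\partial V=M$ is \emph{adapted to $\phi$ at
level $k$} if $\pi_1(M)\to\pi=\pi_1(V)$ is onto and $\phi$ induces an
isomorphism $\pi/\pi^{(k+2)}\cong\Gamma_{k+1}$. Such a $V$ is also adapted at
all lower levels. It has $H_1(V)\cong H_1(M)$ and $H_3(V)=0$, so
$\chi(V)=b_2(V)$.

In this section $V$ is adapted at level $k$. We write $R=\Z\Gamma_k$,
$\cK=\cK_k$, $U=H_2(V;R)$, and $U^*=\Hom_R(U,R)$. Let $\lambda:U\to U^*$ be the
equivariant intersection form.

\begin{lemma}\label{stablyfree}
The module $U$ is stably free of rank $b_2(V)$, and the Kronecker map
$\kappa:H^2(V;R)\to U^*$ is onto.
\end{lemma}

\begin{proof}
For every $R$-module $\mathcal{M}$ and every $j\geq3$ we have
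$H^j(V;\mathcal{M})\cong H_{4-j}(V,M;\mathcal{M})=0$. Take a finite complex
with one vertex that is homotopy equivalent to $V$. By the usual finiteness
argument \cite{wall}, its chain complex over $R$ is chain equivalent to the
truncation
\[
\coker\partial_3\overset{\partial_2}{\longrightarrow}C_1\longrightarrow C_0,
\]
and $\coker\partial_3$ is stably free.

The cokernel of $\partial_2$ is $I_\pi\otimes_{\Z\pi}R$, where $I_\pi$ is the
augmentation ideal. This module depends only on $\pi/\pi^{(k+2)}$, so it agrees
with the corresponding module for $X$. By Lemma \ref{strebel} it has a free
resolution $0\to R^{r-1}\to R^r$. By Schanuel's lemma, $\im\partial_2$ is
stably free, of rank one less than that of $C_1$. Thus
$\coker\partial_3\cong U\oplus\im\partial_2$. It follows that $U$ is stably
free of rank $\chi(V)$, and that every functional on $U$ extends to a cocycle.
\end{proof}

\begin{theorem}\label{coker}
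We have $P_k^{\perp}\subset P_k$ and $\coker\lambda\cong P_k/P_k^{\perp}$.
Hence the following are equivalent: $\lambda$ is nonsingular; $\Bl_k$ vanishes
on $P_k\times P_k$; $P_k=P_k^{\perp}$.
\end{theorem}

\begin{proof}
Let $\mathcal{N}=\ker(\pi_1(M)\to\pi)$. Since $H_1(V;R)$ is the abelianization
of $N_k/\mathcal{N}$, the image of $\mathcal{N}$ in $H_1(M;R)$ is the kernel of
$H_1(M;R)\to H_1(V;R)$. This kernel is $P_k$. The sequence of the pair and
duality give an exact sequence
\[
U\overset{j}{\longrightarrow}H^2(V;R)\overset{\partial}{\longrightarrow}P_k
\longrightarrow0,
\]
with $\lambda=\kappa\circ j$. As $\kappa$ is onto, we obtain
$\coker\lambda\cong P_k/\partial(\ker\kappa)$.

It remains to identify $\partial(\ker\kappa)$. By flatness,
$H^2(V;\cK)=\Hom_R(U,\cK)$. So $\ker\kappa$ is the kernel of
$H^2(V;R)\to H^2(V;\cK)$, which is the image of the Bockstein from
$H^1(V;\cK/R)$. Bocksteins commute up to sign with restriction and duality.
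Therefore an element $x\in H_1(M;R)$ lies in $\partial(\ker\kappa)$ exactly
when $\xi_x$ extends over $V$. By the inflation-restriction sequence, this
happens exactly when $\xi_x$ vanishes on $\mathcal{N}$, that is, on $P_k$. Thus
$\partial(\ker\kappa)=P_k^{\perp}$.

Finally, if $\lambda$ is onto then its kernel is projective of rank zero, and
so is trivial.
\end{proof}

\section{Reducing from Solutions to Ribbon Solutions}

The fundamental group of a solution need not be a quotient of that of its
boundary, and its derived quotients need not be those of a model group. In this
section we show that both can be arranged after stabilizing the knot.

\begin{definition}
A weak $(n)$-solution $W$ is ribbon if it is homotopy equivalent to a finite
2-complex and $\pi_1(\partial W)\to\pi_1(W)$ is onto.
\end{definition}

\begin{proposition}\label{ribbon}
If $K$ has a ribbon weak $(n+1)$-solution $W$, then $K$ is algebraically slice
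of order $n$.
\end{proposition}

\begin{proof}
Let $\pi=\pi_1(W)$, $R=\Z[\pi/\pi^{(n+1)}]$, and $b=b_2(W)$. Let $C_*$ be the
chain complex over $R$ of a presentation complex homotopy equivalent to $W$.
The surfaces lift to cycles $e_1,\dots,e_b\in C_2$ whose intersection matrix is
invertible over $R$. Intersection with $e_i$ is evaluation of a cocycle, so it
extends to a functional on $C_2$. Hence
$C_2=\langle e_1,\dots,e_b\rangle\oplus C'$, where the first summand is free on
the $e_i$. After adding cancelling pairs of generators and relators, we may
assume that $C'$ is free.

Represent each element of a basis of $C'$ by a product of conjugates of the
relators and their inverses. Let $X$ be the 2-complex with the same generators
and with these products as relators, and let $G=\pi_1(X)$. There is a map
$X\to W$ which is onto on fundamental groups and identifies $C_*(X;R)$ with the
summand $C'\to C_1\to C_0$ of $C_*$. Since the $e_i$ give a basis of $H_2(W)$,
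the complex $X$ has the homology of a circle. So $G$ is a model group.

The map $X\to W$ is an isomorphism on $H_1(-;\Z[\pi/\pi^{(k+1)}])$ for each
$k\leq n$. If $G/G^{(k+1)}\cong\pi/\pi^{(k+1)}$, this says that
$G^{(k+1)}/G^{(k+2)}\cong\pi^{(k+1)}/\pi^{(k+2)}$. By induction,
$\Gamma_{n+1}\cong\pi/\pi^{(n+2)}$. We obtain an epimorphism
$\phi:\pi_1(M_K)\to\Gamma_{n+1}$ to which $W$ is adapted at every level
$k\leq n$. The images of the $e_i$ span a nonsingular summand of
$H_2(W;\Z\Gamma_k)$, and by Lemma \ref{stablyfree} this summand is everything.
Theorem \ref{coker} now gives $P_k=P_k^{\perp}$.
\end{proof}

\begin{lemma}\label{homsphere}
If $K$ has a weak $(n+1)$-solution $W$, then there is a knot $J$ in a homology
sphere such that $J$ and $K\#J$ have ribbon weak $(n+1)$-solutions.
\end{lemma}

\begin{proof}
Let $W_0\subset\operatorname{int}W$ be the boundary connected sum of a ball
with regular neighborhoods of the components of the union of the surfaces.
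Build $W$ from $W_0$ with handles of index $1$, $2$, and $3$, and let $W_0'$ be
the union of $W_0$ with the 1-handles. Then $W_0'$ is a 2-handlebody,
$\Phi=\pi_1(W_0')$ maps onto $\pi=\pi_1(W)$, and $H_1(W_0')$ is free abelian.
The standard generators $a_1,\dots,a_m$ of the fundamental groups of the
surfaces form part of a basis of $H_1(W_0')$.

Choose $w_i\in\Phi^{(n+1)}$ with the same image in $\pi$ as $a_i$. The elements
$a_iw_i^{-1}$ lie in $\ker(\Phi\to\pi)$. Extend them to a finite subset of this
kernel that represents a basis of $\ker(H_1(W_0')\to H_1(W))$. For each element
of the subset, introduce a cancelling pair of 2- and 3-handles, and slide the
new 2-handle over the old ones until its attaching circle represents that
element. Let $W_1$ be the union of $W_0'$ with the new 2-handles only.

By construction $W_1\to W$ is a homology equivalence, and each $a_i$ lies in
$\pi_1(W_1)^{(n+1)}$. The closure of $W\setminus W_1$ is a homology cobordism
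obtained from $M_K\times I$ by attaching 1- and 2-handles. By general position,
these may be attached in the interior of $E(K)$. They then define a homology
cobordism $C$, rel boundary, from $E(K)$ to the exterior of a knot $K_1$ in a
homology sphere, and $\partial W_1=M_{K_1}$. Being a 2-handlebody, $W_1$ is a
ribbon weak $(n+1)$-solution for $K_1$.

Let $J=K_1\#-K$. Suitably oriented, $C$ has boundary
$E(K_1)\cup-E(K)=M_J$. It is a homology circle, it is homotopy equivalent to a
2-complex, and it is built from $E(K_1)\times I$ with 2- and 3-handles. So $C$
is a ribbon solution for $J$, with no surfaces. In the same way $E(K)\times I$
is a ribbon solution for $K\#-K$. Glue $W_1$ to $E(K)\times I$ along the
surgery solid tori in their boundaries. By the Mayer--Vietoris sequence and van
Kampen's theorem, the result is a ribbon weak $(n+1)$-solution for
$K_1\#K\#-K=K\#J$.
\end{proof}

To move $J$ into $S^3$ we push surgery curves deep into the derived series.
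This idea was used by Davis \cite{davis} to compare knots in homology spheres
with knots in $S^3$.

\begin{theorem}\label{necessary}
If a knot $K$ in $S^3$ has a weak $(n+1)$-solution, then $K$ is stably
algebraically slice of order $n$.
\end{theorem}

\begin{proof}
Let $J\subset Y$ be given by Lemma \ref{homsphere}. Any homology sphere can be
changed into $S^3$ by a sequence of $\pm1$ surgeries on knots. By Proposition
\ref{ribbon}, it is enough to show that the conclusion of Lemma
\ref{homsphere} can be carried through one such surgery, say on
$\gamma\subset Y$.

Take a Seifert surface $S$ for $\gamma$ in the form of a disk with thin bands,
disjoint from $J$. Let $H=\pi_1(E(J))$. The quotient of $H$ by the normal
closure of a meridian is perfect. So every element of $H$ is congruent, modulo
$H^{(n+1)}$, to a product of conjugates of the meridian and its inverse.
Passing a band of $S$ through $J$ multiplies the corresponding generator of
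$\pi_1(S)$ by any such conjugate that we choose. After an isotopy of $S$ in
$Y$, we may therefore assume that $\pi_1(S)$ maps into $H^{(n+1)}$.

Both $M_J$ and $M_{K\#J}$ contain $E(J)$. To each of the two solutions attach a
2-handle along $\gamma$ with the given framing $\pm1$. The new boundaries are
$M_{J'}$ and $M_{K\#J'}$, where $J'$ is the image of $J$ after the surgery. The
first homology is unchanged. The second homology gains one generator,
represented by the union of $S$ with the core of the handle. This surface has
self-intersection $\pm1$ and misses the others. Each new manifold is homotopy
equivalent to a 2-complex. Its fundamental group is a quotient of that of the
trace of the surgery, and hence of that of its boundary. So both are ribbon
weak $(n+1)$-solutions.
\end{proof}

\section{L-Theory of the Derived Quotients}

Fix a model group $G$ with presentation complex $X$, and an integer $k\geq1$.
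In this section we write
\[
\widehat{Q}=\Gamma_k,\qquad Q=\Gamma_{k-1},\qquad A=G^{(k)}/G^{(k+1)} .
\]
Thus $Q$ is infinite and torsion-free. Let $\widetilde{X}$ and $T$ be the
$Q$-covers of $X$ and $B\widehat{Q}$, so that $T$ is a $K(A,1)$. We study the
map $B\widehat{Q}\to BQ$ first in ordinary homology, then in K-homology, and
finally in L-theory.

\begin{lemma}\label{homology}
For every abelian group $\Lambda$ and every $p\geq2$, the map
$H_p(\widehat{Q};\Lambda)\to H_p(Q;\Lambda)$ is zero.
\end{lemma}

\begin{proof}
Let $\tau$ be the quotient complex $C_1(T)/\partial C_2(T)\to C_0(T)$. The map
$\widetilde{X}\to T$ is an isomorphism on $H_0$ and $H_1$, and
$H_2(\widetilde{X})=0$. So $C_*(\widetilde{X})\to\tau$ is a quasi-isomorphism.
Since $C_*(T)$ is free over $\Z Q$, its projection to $\tau$ lifts up to
homotopy to a chain map $C_*(T)\to C_*(\widetilde{X})$. The composite of this
lift with $C_*(\widetilde{X})\to C_*(EQ)$ is the identity on $H_0$, and so is
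homotopic to the natural map. Hence the map in the statement factors through
$H_p(X;\Lambda)=0$.
\end{proof}

This lemma will handle L-theory at the prime $2$. At odd primes it only shows
that the classes in question are torsion, and the homology of groups of this
kind does contain odd torsion (see \cite{hs} for the free case, which goes back
to Kuz'min). We need the following statement about complex K-homology.

\begin{proposition}\label{Khomology}
There are a connected 3-dimensional complex $D$ and a map $D\to BQ$ such that
the image of $\KU_*(B\widehat{Q})$ in $\KU_*(BQ)$ is contained in the image of
$\KU_*(D)$.
\end{proposition}

The proof uses two lemmas, for which we set up some notation. Let $Y$ be the
1-skeleton of $\widetilde{X}$. It is the Cayley graph of $Q$ on $r$ generators.
Let $F$ be the free group on these generators, let $N=\pi_1(Y)\subset F$, and
let $T'$ be the $Q$-cover of $B(F/[N,N])$. Thus $T'$ is a $K(H_1(Y),1)$. The
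group $F/[N,N]$ maps onto $\widehat{Q}$, and we choose the classifying spaces
so that $Y\subset T'\subset T$.

Let $S$ be the unreduced suspension of $Y$. There is a cofiber sequence of
based $Q$-spaces
\[
Y_+\longrightarrow S^0\overset{a}{\longrightarrow}S .
\]
For a based $Q$-complex $W$, put
$\KU^Q_*(W)=\widetilde{\KU}_*(EQ_+\wedge_QW)$. Smashing with $a$ gives a
natural map
\[
a_W:\KU^Q_*(W)\to\KU^Q_*(W\wedge S).
\]

\begin{lemma}\label{free}
If $W=T'_+\wedge W'$ for some based $Q$-complex $W'$, then $a_W=0$.
\end{lemma}

\begin{proof}
Each class comes from $Z_+\wedge W'$, where $Z\subset T'$ is a connected
$Q$-subcomplex containing $Y$ with $Z/Q$ finite. For a based $Q$-complex $E$,
let $h_Z(E)$ be the group of equivariant homotopy classes of maps from
$\Sigma^\infty Z_+$ to the spectrum $\KU\wedge E$, where $Q$ acts trivially on
$\KU$. This is a module over $h_Z(S^0)=\KU^0(Z/Q)$. The map
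$Z_+\to Z_+\wedge S$ factors through the diagonal $Z_+\to Z_+\wedge Z_+$. So it
suffices to show that $a_*(1)=0$ in $h_Z(S)$.

Since $Z$ is free and cocompact, $h_Z(Q_+\wedge S^j)$ is the compactly
supported group $\KU^j_c(Z)$. This is the analogue of the isomorphism
$H^j(Z/Q;\Z Q)\cong H^j_c(Z)$, and is proved in the same way, one orbit of
cells at a time. The cell structure of $Y$ therefore gives an exact sequence
\begin{equation}\label{cells}
\KU^0_c(Z)\longrightarrow h_Z(Y_+)\longrightarrow\KU^1_c(Z)^r
\overset{d}{\longrightarrow}\KU^1_c(Z),
\end{equation}
where $d$ is the matrix of $\partial_1:C_1(Y)\to C_0(Y)$ over $\Z Q$, acting by
translations.

A word in $F$ traces out a 1-chain in $Y$ starting at the base vertex. This
defines a crossed homomorphism $F/[N,N]\to C_1(Y)$, given by the Fox
derivatives, and hence a class
\[
c\in H^1(Z/Q;C_1(Y))\cong H^1_c(Z)^r .
\]
Its composite with $\partial_1$ is the principal crossed homomorphism
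$g\mapsto g-1$. So the matrix of $\partial_1$ annihilates $c$. The inclusion of
$U(1)$ in the infinite unitary group induces a natural \emph{additive} map
$\sigma:H^1_c(Z)\to\KU^1_c(Z)$. It follows that $d(\sigma c)=0$. Choose
$u\in h_Z(Y_+)$ mapping to $\sigma c$.

Now restrict from $Z$ to $Y$. The $i$th component of $c|_Y$ is represented by
the map $Y\to S^1$ that collapses everything outside the $i$th edge leaving the
base vertex. Hence $u|_Y$ and the class of the identity map of $Y_+$ have the
same image in $\KU^1_c(Y)^r$. Since $Y$ is an infinite connected graph,
$\KU^0_c(Y)=0$. By (\ref{cells}) for $Y$, these two classes are equal.

Let $v\in\KU^0(Z/Q)$ be the image of $u$ under $Y_+\to S^0$. We have shown that
$v$ restricts to $1$ on $Y/Q$. So $v$ has rank one on the finite connected
complex $Z/Q$, and is a unit. By exactness $v\cdot a_*(1)=a_*(v)=0$, and hence
$a_*(1)=0$.
\end{proof}

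\begin{lemma}\label{relative}
If $W=T/T'$, then $a_W=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{strebel}, there is an exact sequence of $\Z Q$-modules
\[
0\to C_2(\widetilde{X})\to H_1(Y)\to A\to0
\]
in which $A$ is torsion-free. The K-homology of a torsion-free abelian group is
naturally its exterior algebra, graded modulo two. So $\KU_*(T')\to\KU_*(T)$ is
onto, and $\widetilde{\KU}_*(W)$ is a shift of the kernel of
$\bigwedge^*H_1(Y)\to\bigwedge^*A$. In each exterior degree this kernel has a
finite filtration with quotients
\[
\textstyle\bigwedge^jC_2(\widetilde{X})\otimes_\Z\bigwedge^iA,\qquad j\geq1 .
\]
Being torsion-free, $Q$ acts freely on the set of nonempty finite sets of
2-cells of $\widetilde{X}$. So $\bigwedge^jC_2(\widetilde{X})$ is a free
$\Z Q$-module, and the displayed modules are induced from the trivial group.
Hence $H_p(Q;\widetilde{\KU}_*(W))=0$ for $p>0$. The homotopy orbit spectral
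sequence now shows that $\widetilde{\KU}_*(W)\to\KU^Q_*(W)$ is onto. The map
$a_W$ vanishes on its image, because $a$ is null-homotopic once the action is
forgotten.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Khomology}]
Let $x\in\KU_*(B\widehat{Q})=\KU^Q_*(T_+)$. By Lemma \ref{relative}, the class
$a_{T_+}(x)$ maps to zero in $\KU^Q_*((T/T')\wedge S)$, so it comes from
$\KU^Q_*(T'_+\wedge S)$. By Lemma \ref{free}, a second application of $a$ kills
it. Collapsing $T$ to a point, we see that the image of $x$ in
$\KU^Q_*(S^0)=\KU_*(BQ)$ dies in $\KU^Q_*(S\wedge S)$. But $S\wedge S$ is the
cofiber of $(Y*Y)_+\to S^0$, where $Y*Y$ is the join. The action of $Q$ on the
join is free, so we may take $D=(Y*Y)/Q$.
\end{proof}

Let $\mathbb{L}$ be the periodic quadratic L-spectrum of $\Z$. Its homotopy
groups are $\Z,0,\Z/2,0$ in degrees $0,1,2,3$ modulo four. We use two known
results.

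\begin{theorem}[Wegner \cite{wegner}]\label{FJ}
Solvable groups satisfy the Farrell--Jones conjecture in K- and L-theory. In
particular, if $\Gamma$ is torsion-free and solvable, then $L_*(\Z\Gamma)$ is
independent of the decoration, and the natural assembly map
$H_*(B\Gamma;\mathbb{L})\to L_*(\Z\Gamma)$ is an isomorphism.
\end{theorem}

\begin{theorem}[Sullivan; see Taylor and Williams \cite{tw}]\label{Lspectrum}
The spectrum $\mathbb{L}_{(2)}$ is a wedge of Eilenberg--MacLane spectra, and
$\mathbb{L}[1/2]\simeq\KO[1/2]$.
\end{theorem}

\begin{theorem}\label{Ltheory}
For every model group and every $k\geq0$, the image of
$L_4(\Z\Gamma_k)\to L_4(\Z\Gamma_{k-1})$ is the summand $L_4(\Z)$.
\end{theorem}

\begin{proof}
For $k=0$ there is nothing to prove. For $k\geq1$, by Theorem \ref{FJ}, we must
show that any $y\in\widetilde{H}_4(BQ;\mathbb{L})$ that comes from
$\widetilde{H}_4(B\widehat{Q};\mathbb{L})$ is zero.

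After localizing at $2$, the functor $\widetilde{H}_4(-;\mathbb{L})$ is a sum
of ordinary homology groups in positive even degrees. So $y$ vanishes at $2$ by
Lemma \ref{homology}. After inverting $2$, the spectrum $\mathbb{L}$ becomes a
retract of $\KU[1/2]$. By Proposition \ref{Khomology}, $y$ then comes from
$\widetilde{H}_4(D;\mathbb{L})[1/2]$. This group is zero, since $D$ is
connected and 3-dimensional and the homotopy of $\mathbb{L}[1/2]$ lies in
degrees divisible by four. Hence $y=0$.
\end{proof}

\section{Constructing Solutions}

We now build an $(n)$-solution from the algebraic data. We first find an
adapted 4-manifold that is spin away from a single surface, and then remove
that surface.

\begin{lemma}\label{bordism}
Suppose that $K$ has Arf invariant zero and that
$\phi:\pi_1(M_K)\to\Gamma_{n+2}$ is an epimorphism. Then $M=M_K$ bounds a
manifold $V$, adapted at level $n$, that contains a closed connected embedded
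surface $F$ with the following properties: $F\cdot F=1$, the group $\pi_1(F)$
maps into $\pi_1(V)^{(n+1)}$, and $V\setminus F$ is spin.
\end{lemma}

\begin{proof}
Put $\Gamma=\Gamma_{n+1}$ and choose a spin structure on $M$. The group
$\Omega_3^{\mathrm{spin}}(B\Gamma)$ is filtered by subquotients of
$H_3(\Gamma)$, $H_2(\Gamma;\Z/2)$, and $H_1(\Gamma;\Z/2)$. Since
$M\to B\Gamma$ lifts to $B\Gamma_{n+2}$, its class in $H_3(\Gamma)$ is zero by
Lemma \ref{homology}.

Since $H_2(G)=0$, we have $H_2(\Gamma)\cong G^{(n+2)}/[G,G^{(n+2)}]$. This
group is generated by tori that map into the abelian subgroup
$\Gamma^{(n+1)}$, and it maps onto $H_2(\Gamma;\Z/2)$ because $H_1(\Gamma)$ is
free. So there is a union $F_0$ of such tori for which $[M]-[F_0\times S^1]$
lies in the lowest filtration. Here $S^1$ has the nonbounding spin structure
and maps to a point. The lowest filtration injects into
$\Omega_3^{\mathrm{spin}}(B\Z)\cong\Z/2$ under abelianization. In that group
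$M$ represents the Arf invariant of $K$, and $F_0\times S^1$ represents zero
because its map to $B\Z$ is null-homotopic. Thus there is a spin bordism $V_0$
over $B\Gamma$ from $M$ to $F_0\times S^1$, which we may take to be connected.

We alter $V_0$ by spin surgeries on interior circles that are trivial in
$\Gamma$. Each generator of $\pi_1(V_0)$ has the same image in $\Gamma$ as some
element of $\pi_1(M)$. So finitely many surgeries make
$\pi_1(M)\to\pi_1(V_0)$ onto. The group $\Gamma$ is finitely presented in the
variety of groups of derived length at most $n+2$. So finitely many further
surgeries make the kernel of $\pi_1(V_0)\to\Gamma$ equal to
$\pi_1(V_0)^{(n+2)}$.

Let $V=(V_0\cup F_0\times D^2)\#\mathbb{CP}^2$. It is adapted at level $n$, and
$w_2(V)$ is dual to $F_0\sqcup\mathbb{CP}^1$. Join the components of this
surface by tubes to obtain $F$.
\end{proof}

If $\Gamma$ is torsion-free, a self-conjugate element of $\Z\Gamma$ with even
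augmentation has the form $y+\overline{y}$, and $y$ is unique modulo elements
$z-\overline{z}$. So the intersection form over $\Z\Gamma$ of a spin 4-manifold
has a unique quadratic refinement. We use this below without further comment.

\begin{theorem}\label{sufficient}
Suppose that $K$ has Arf invariant zero, that $G$ is a model group, and that
$\phi:\pi_1(M_K)\to\Gamma_{n+2}$ is an epimorphism for which $\Bl_n$ vanishes
on $P_n\times P_n$. Then $K$ is $(n)$-solvable.
\end{theorem}

\begin{proof}
Take $V$ and $F$ from Lemma \ref{bordism}, and put $\pi=\pi_1(V)$. By Theorem
\ref{coker}, the intersection form on $U=H_2(V;\Z\Gamma_n)$ is nonsingular. The
surface $F$ lifts to a class $c\in U$ with $\lambda(c,c)=1$. Hence the
orthogonal complement $U_0$ of $c$ is nonsingular and stably free of rank
$b_2(V)-1$. After connected sums with $S^2\times S^2$ away from $F$, we may
assume that $U_0$ is free.

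Let $V_1$ be the exterior of $F$. The map
$U\to H_2(V,V_1;\Z\Gamma_n)\cong\Z\Gamma_n$ is intersection with $c$, so a
basis of $U_0$ lifts to classes $u_i\in H_2(V_1;\Z\Gamma_n)$. Since $V_1$ is
spin, $U_0$ defines an element of $L_4(\Z\Gamma_n)$. Put $R=\Z\Gamma_{n-1}$. By
Theorem \ref{Ltheory},
\begin{equation}\label{witt}
[U_0\otimes R]\in L_4(\Z)\subset L_4(R).
\end{equation}

The new boundary component $Y$ of $V_1$ is the circle bundle of Euler number
one over $F$. If $F$ has genus $g$, then $H_1(Y)\cong\Z^{2g}$. Choose a simply
connected spin manifold $Z$ bounded by $Y$, with the spin structure induced
from $V_1$, and let $W=V_1\cup_YZ$. This manifold is spin. Its fundamental
group is the quotient of $\pi$ by the normal closure of $\pi_1(F)$. Therefore
$H_1(M_K)\cong H_1(W)$ and $\pi_1(W)/\pi_1(W)^{(n)}=\Gamma_{n-1}$.

We next exhibit $b_2(W)$ classes in $H_2(W;R)$. The first are the images of the
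$u_i$. Since $H_1(Y)$ is torsion-free, $H_2(Z)=H_2(Y)\oplus Z_0$, where
$H_2(Y)$ is the radical and the form on $Z_0$ is unimodular. Take a basis
$z_1,\dots,z_m$ of $Z_0$ and a basis $t_1,\dots,t_{2g}$ of $H_2(Y)$.

The class $c$ shows that $H_2(V;R)\to H_2(V,V_1;R)$ is onto. So $H_1(V_1;R)$
injects into $H_1(V;R)=\pi^{(n)}/\pi^{(n+1)}$. Since $\pi_1(Y)$ maps into
$\pi^{(n+1)}$, the map $H_1(Y;R)\to H_1(V_1;R)$ is zero. Also $H_1(Z;R)=0$. By
the Mayer--Vietoris sequence, there are classes
$s_1,\dots,s_{2g}\in H_2(W;R)$ whose boundaries form the basis of $H_1(Y;R)$
dual to the $t_j$.

Order the classes as $(t;\,u,z;\,s)$. Their intersection matrix is
\[
\begin{pmatrix}0&0&I\\0&\Lambda&*\\I&*&*\end{pmatrix},
\qquad\Lambda=(U_0\otimes R)\oplus(Z_0\otimes R).
\]
Their number is
\[
b_2(V)-1+m+4g=\chi(V)-\chi(F)+\chi(Z)=\chi(W)=b_2(W).
\]
The matrix is invertible, and the $t_j$ span a sublagrangian, so the form is
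Witt equivalent to $\Lambda$. By (\ref{witt}) its class lies in $L_4(\Z)$.
Applying the augmentation, we see that this class is determined by the
signature of $W$.

Both spin structures on $M_K$ extend over $W$. Hence $W$ can be glued to the
zero-framed trace of $K$, which has signature zero, to form a closed spin
manifold. By Rokhlin's theorem the signature of $W$ is divisible by $16$.
Connected sums with suitably oriented $K3$ surfaces make it zero, and then the
Witt class vanishes. After further connected sums with $S^2\times S^2$, the
form is hyperbolic. Lemma \ref{tubing} completes the proof.
\end{proof}

We can now assemble the main result.

\begin{proof}[Proof of the Main Theorem]
Part (1) is a special case of Theorem \ref{necessary}. For part (2), a knot
that is algebraically slice of order $n+1$ satisfies the hypotheses of Theorem
\ref{sufficient}, and so lies in $\cF_n$. If $J$ and $K\#J$ are both of this
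kind, then $K\in\cF_n$, because $\cF_n$ is a subgroup of $\mathcal{C}$.
\end{proof}

\section{Applications}\label{applications}

Leidy \cite{leidy} showed that the Alexander modules of orders at most $n$ do
not determine the $n$th-order linking form $\Bl_n(K)$ of a knot exterior. Our
first application shows that a slightly deeper quotient of the knot group, with
its peripheral elements, determines both that form and the class of the knot in
$\mathcal{C}/\cF_n$.

\begin{corollary}\label{groups}
Let $K_0$ and $K_1$ be knots with groups $G_0$ and $G_1$. Suppose that there is
an isomorphism $G_1/G_1^{(n+3)}\to G_0/G_0^{(n+3)}$ taking meridian to meridian
and longitude to longitude. Then $K_0\#-K_1$ is $(n)$-solvable, and
$\Bl_k(K_0)\cong\Bl_k(K_1)$ for $0\leq k\leq n$.
\end{corollary}

\begin{proof}
The zero surgery on $K_0\#-K_1$ is $M=E(K_0)\cup-E(K_1)$. With $G_0$ as the
model group, the isomorphism defines an epimorphism
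$\phi:\pi_1(M)\to\Gamma_{n+2}$. The two knots have the same Alexander
polynomial, so $K_0\#-K_1$ has Arf invariant zero. Take $V$ from Lemma
\ref{bordism}, and use coefficients in $\Z\Gamma_k$ with $k\leq n$.

Each inclusion $E(K_i)\to V$ is an isomorphism on $H_0$ and $H_1$, and
$H_2(E(K_i))=0$ by Lemma \ref{strebel}. Hence $H_j(V,E(K_i))=0$ for $j\leq1$,
and $U\cong H_2(V,E(K_i))$. The intersection form is therefore the composite of
isomorphisms
\[
U\cong H_2(V,E(K_0))\cong H^2(V,E(K_1))\cong U^* .
\]
By Theorem \ref{coker}, $\Bl_k$ vanishes on $P_k\times P_k$. Theorem
\ref{sufficient} gives the first claim.

For the second, let $f$ be the induced isomorphism from the $k$th-order
Alexander module of $K_1$ to that of $K_0$. For each $x$, the class $f(x)-x$ in
$H_1(M;\Z\Gamma_k)$ lies in $P_k$. A nonzero multiple of any cycle in $E(K_i)$
bounds a chain in $E(K_i)$. So the two pieces are orthogonal, and the linking
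form of $M$ restricts on them to $\Bl_k(K_0)$ and $-\Bl_k(K_1)$. Thus
$\Bl_k(K_0)(f(x),f(y))=\Bl_k(K_1)(x,y)$.
\end{proof}

\begin{remark}
For $n\geq3$, the index $n+3$ in Corollary \ref{groups} cannot be replaced by
$n$. Cochran and Kim \cite{ck} construct knots by genetic infection whose
groups agree modulo the $n$th derived subgroup, with their peripheral elements,
but whose difference is not $(n)$-solvable.
\end{remark}

Casson and Gordon \cite{cg} proved that a fibered knot is homotopy ribbon
exactly when its closed monodromy extends over a handlebody. The next result is
a finite-order analogue of the ``if'' direction.

\begin{corollary}
Let $K$ be a fibered knot with closed monodromy $f:\Sigma\to\Sigma$. Suppose
that $\Sigma$ bounds a handlebody $H$, with fundamental group $F$, such that
$f_*$ takes the kernel of $\pi_1(\Sigma)\to F/F^{(n+2)}$ onto itself. Then $K$
is $(n)$-solvable.
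\end{corollary}

\begin{proof}
Lift the induced automorphism of $F/F^{(n+2)}$ to an endomorphism of $F$, and
let $G$ be the fundamental group of its mapping torus. It has a presentation of
deficiency one, and $H_1(G)\cong\Z$ because $H_1(G)$ is an infinite quotient of
$H_1(M_K)$. The group $G^{(1)}$ is the direct limit of copies of $F$ under the
endomorphism. Hence $\Gamma_{n+2}=(F/F^{(n+2)})\rtimes\Z$, and $\pi_1(M_K)$
maps onto this group. The kernel of $H_1(\Sigma)\to H_1(H)$ is an
$f$-invariant Lagrangian. So the Alexander polynomial satisfies the Fox--Milnor
condition, and the Arf invariant is zero.

The $\Gamma_n$-cover of $M_K$ is $\widetilde{\Sigma}\times\mathbb{R}$, where
$\widetilde{\Sigma}$ bounds the $F/F^{(n)}$-cover $\widetilde{H}$ of $H$. The
module $P_n$ is the kernel of
$H_1(\widetilde{\Sigma})\to H_1(\widetilde{H})$, so the intersection form of
$\widetilde{\Sigma}$ vanishes on it. Represent $x,y\in P_n$ by cycles at
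heights $0$ and $1/2$. Let $\alpha$ be a 2-chain with $\partial\alpha=x\gamma$,
where $0\neq\gamma\in\Z\Gamma_n$. The slice of $\alpha$ at a half-integer
height is homologous, up to sign, to the part of $x\gamma$ lying below that
height, and this part lies in $P_n$. Therefore $\alpha$ has intersection number
zero with every translate of $y$. Thus $\Bl_n(x,y)=0$, and Theorem
\ref{sufficient} applies.
\end{proof}

Finally, recall from \cite{chh} that $K$ is \emph{$n$-positive} if it bounds a
disk $\Delta$ in a simply connected positive definite 4-manifold $V$ with
boundary $S^3$, where $H_2(V)$ has a basis of disjoint surfaces in
$V\setminus\Delta$ whose fundamental groups map into
$\pi_1(V\setminus\Delta)^{(n)}$. Cochran, Harvey, and Horn showed that such a
knot lies in the $n$th term of a non-spin variant of the solvable filtration.
At the cost of two levels, the spin condition can be restored.

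\begin{corollary}
Every knot with a weak $(n+2)$-solution is $(n)$-solvable. In particular, every
$(n+2)$-positive knot is $(n)$-solvable.
\end{corollary}

\begin{proof}
Combine Theorem \ref{necessary} with part (2) of the Main Theorem. For an
$(n+2)$-positive knot, the exterior of $\Delta$ is a weak $(n+2)$-solution.
\end{proof}

\end{document}
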